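\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{rem}{Remark}

\begin{document}

\title{Real zeros of nonnegative ternary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nonnegative ternary forms of degree $2k$ with finitely many real zeros.
We prove that the largest possible number of zeros is $\frac32k^2+O(k)$.
Thus Petrovsky's upper bound is asymptotically sharp, which settles the asymptotic form of a problem of Choi, Lam and Reznick; the previous lower bound was $\frac43k^2+O(k)$.
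We show that the same constant governs nonnegative sections on every real projective surface with a real point, and we determine asymptotically the number of nodes needed for cubature in the plane.
\end{abstract}
\maketitle

\section{Introduction}

A real ternary form that takes no negative values vanishes either along a curve or at finitely many points of $\R P^2$. This note is about the number of these points. Its maximum over forms of degree $2k$ is denoted by $\delta(k)$. It is also the largest finite number of real points on a real plane curve of degree $2k$, and the largest finite number of global minimizers of a polynomial of degree $2k$ in two variables. A sum of squares gives at most $k^2$ points, while Robinson's sextic already has ten.

The problem of finding $\delta(k)$ and its rate of growth goes back to Choi, Lam and Reznick \cite{CLR}, who showed that $\delta(k)/k^2$ has a limit and that this limit is at least $\frac{10}9$. Petrovsky's inequality \cite{P} gives $\delta(k)\le\frac32k(k-1)+1$. The best lower bound known to us is $\frac43k^2+O(k)$, due to Brugall\'e, Degtyarev, Itenberg and Mangolte \cite{BDIM}, who also consider some other surfaces.

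Our principal results are in Section~\ref{plane} and Section~\ref{surfaces}, which deal with the plane and with an arbitrary real surface, respectively. In Section~\ref{plane} we construct, for every $k\geq4$, a nonnegative form showing that
$$\delta(k)\ \geq\ \tfrac32k(k-2)-\tfrac{33}2$$
(Theorem~\ref{main}). Hence the limit of $\delta(k)/k^2$ is $\frac32$. It follows that the bound of Riener and Schweighofer \cite{RS} for the number of nodes of plane cubature formulas is asymptotically sharp (Corollary~\ref{cubature}). In Section~\ref{surfaces} we prove that for an ample real line bundle $L$ on a surface with a real point, the corresponding maximum for sections of $2kL$ is asymptotic to $\frac32L^2k^2$ (Theorem~\ref{general}). We do not determine the exact value of $\delta(k)$: the two bounds still differ by about $3k/2$.

One step of the construction has a parallel in Salepci's work on real Lefschetz fibrations \cite{S}. There a real fibration is read along the real line of its base as a chain of real structures on the fiber, which change at the critical values. In particular, a critical point of the form $z_1^2+z_2^2$ makes a real circle of the fiber disappear. We first produce polynomials with the right number of zeros which can be negative in one quadrant only. We then remove this quadrant by passing to a genus-one fibration whose fibers have two real circles on one side of a critical value and none on the other. No theorem of \cite{S} is needed for this. Multiplying zeros by a ramified covering is a device of \cite{CLR, BDIM}, and the products over sign changes that we use are familiar from the theory of Harnack curves (cf. \cite{KOS}). The new point is that the zeros can be placed so that the covering keeps them while omitting the whole quadrant.

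The paper is arranged as follows. Section~\ref{defs} fixes the terminology and recalls the upper bound. In Section~\ref{fibration} we describe the fibration and reduce the problem to polynomials that are nonnegative on three quadrants. Such polynomials are built in Section~\ref{chains} from a three-term recurrence. The two constructions are combined in Section~\ref{plane}. In the last section the resulting forms are glued together on an arbitrary surface.

\section{Basic definitions}\label{defs}

By a {\em real surface} we mean a smooth connected complex projective surface $X$ defined over $\R$. Its real part is denoted by $X_\R$. Line bundles and sections are assumed to be real, and tensor powers are written additively. A section of $2L$ has a well-defined sign at each point of $X_\R$.

\begin{dfn}
A section of $2L$ is called {\em finite} if it is nonnegative on $X_\R$ and has finitely many zeros there. We denote by $\delta(X,L)$ the largest number of real zeros of a finite section of $2L$, and we put $\delta(k)=\delta(\PP^2,\OO(k))$.
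\end{dfn}

\begin{rem}\label{reduced}
The value $\delta(k)$ is attained by a form without multiple factors. Indeed, the product of the distinct real irreducible factors of a finite form has the same finite set of real zeros. It therefore has constant sign and even degree, and the degree $2k$ can be restored by multiplying by generic definite quadratic forms.
\end{rem}

The next two statements are known (cf. \cite{P, CLR, BDIM}). We include their short proofs.

\begin{prop}\label{upper}
If $L$ is ample, then $\delta(X,kL)\le\frac32L^2k^2+O(k)$. For the plane, $\delta(k)\le\frac32k(k-1)+1$.
\end{prop}

\noindent{\it Proof:}
We may assume that $kL$ is very ample. Let $s$ be a finite section of $2kL$ with $N$ real zeros, and let $h$ be a section of $2kL$ which is positive on $X_\R$ and has a smooth divisor. For small $\eps>0$ the divisor of $\eps h-s$ is smooth, and the set $\{s/h\le\eps\}\subset X_\R$ is homotopy equivalent to the zero set of $s$. So the double cover $Y$ given by $z^2=\eps h-s$ has $\chi(Y_\R)=2N$. The Comessatti--Petrovsky inequality $|\chi(Y_\R)-1|\le h^{1,1}(Y)-1$, valid for every real surface (see \cite{DK}), gives $2N\le h^{1,1}(Y)$.

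We have $h^{1,1}(Y)=\chi(Y)-2\chi(\OO_Y)+2q(Y)$, where $q(Y)=q(X)$ by Kodaira vanishing and
$$\chi(Y)=2\chi(X)+2kL\cdot(2kL+K_X),\qquad \chi(\OO_Y)=2\chi(\OO_X)+\tfrac12kL\cdot(kL+K_X).$$
Thus $h^{1,1}(Y)=3L^2k^2+O(k)$. For the plane the exact value is $3k^2-3k+2$.
\hfill$\Box$\\

\begin{lem}\label{interpolation}
Let $X$ be $\PP^2$ or $\PP^1\times\PP^1$, and let $p_1,\dots,p_N$ be the real zeros of a finite section of $2L$ without multiple factors. Then sections of $2L$ take arbitrary real values at $p_1,\dots,p_N$.
\end{lem}

\noindent{\it Proof:}
Let $C$ be the divisor of the section, $\nu:\tilde C\to C$ its normalization and $\mathcal A\subset\OO_C$ the conductor. By adjunction, $\mathcal A(C)=\nu_*(\omega_{\tilde C}\otimes\nu^*\omega_X^{-1})$. Since $-K_X$ is ample, $H^1(\mathcal A(C))=0$. We also have $H^1(\OO_X)=0$, so $H^0(\OO_X(C))$ maps onto the space of sections of $(\OO_C/\mathcal A)(C)$. The points $p_j$ are singular on $C$, hence lie in the support of this sheaf. It remains to take real parts.
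\hfill$\Box$\\

\section{A fibration that loses its real circles}\label{fibration}

In the plane with coordinates $(x,v)$ we consider the union of three closed quadrants
$$Q=\{(x,v)\in\R^2:\ x\le0\ \text{ or }\ v\le0\}.$$
By the {\em weight} of a monomial $x^pv^q$ we mean $p+4q$. The weight of a polynomial is the largest weight of its monomials.

\begin{dfn}
A real polynomial $F(x,v)$ is called {\em admissible} if it is nonnegative on $Q$ and has finitely many zeros in $Q$.
\end{dfn}

For $A,B>0$ we put $\rho_A(x)=-Ax(x-1)^2$ and consider the affine surface
$$E:\quad w^2+(y^2-B)^2=\rho_A(x),$$
fibered over the $x$-line in curves of genus one. For small negative $x$, the fiber has two real circles. Over $x=0$ there are two critical points, and in the coordinates $z_1=w$, $z_2=y^2-B$ both have the form $z_1^2+z_2^2$ (the model $\xi_+$ of \cite{S}). Past this critical value the real structure acts antipodally on both vanishing cycles, and the fibers have no real points. The only exception is the fiber over $x=1$, which has two solitary real points.

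Consequently the function $v=w^2$, regarded as a polynomial in $(x,y)$, is never positive for $x>0$, and yet it comes back to zero over $x=1$. We use both properties.

\begin{prop}\label{fold}
Let $F$ be an admissible polynomial of weight at most $2k$. Assume that for some $A>0$ at least $N$ real zeros of $F$ satisfy $v<\rho_A(x)$. Then $\delta(k)\geq4N$.
\end{prop}

\noindent{\it Proof:}
Choose $B>0$ so that $\rho_A(x)-v<B^2$ at these $N$ zeros, and put
$$\Psi(x,y)=\bigl(x,\ \rho_A(x)-(y^2-B)^2\bigr),\qquad f=F\circ\Psi .$$
The map $\Psi$ has finite fibers, and $\Psi(\R^2)\subset Q$ because $\rho_A(x)\le0$ for $x\geq0$. Hence $f$ is nonnegative on $\R^2$ and has finitely many real zeros. Each of the $N$ zeros has four real preimages, given by $y^2=B\pm\sqrt{\rho_A(x)-v}$.

The second component of $\Psi$ has degree $4$, so $\deg f\le2k$. This degree is even since $f\geq0$. We homogenize $f$ in its own degree, which adds only finitely many zeros, and multiply by a power of a positive definite quadratic form if $\deg f<2k$.
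\hfill$\Box$\\

\begin{rem}
Zeros with $x<0$ satisfy the hypothesis once $A$ is large. Zeros with $x>0$ and $v<0$ then have to lie very close to the line $x=1$. So we need admissible polynomials whose zeros in this quadrant can be moved towards one vertical line while everything else stays under control.
\end{rem}

\section{Admissible polynomials associated to chains}\label{chains}

Let $G(\sigma,w)$ be a real polynomial. We call $G(-\sigma,w)$, $G(\sigma,-w)$ and $G(-\sigma,-w)$ its {\em sign changes}. As above, the monomial $\sigma^pw^q$ has weight $p+4q$.

\begin{dfn}
The {\em norm} of $G$ is the real polynomial $F(x,v)$ defined by
$$F(\sigma^2,w^2)=G(\sigma,w)\,G(-\sigma,w)\,G(\sigma,-w)\,G(-\sigma,-w).$$
\end{dfn}

\begin{lem}\label{norm}
If $G$ has weight at most $k$ and is coprime to each of its sign changes, then its norm is admissible and has weight at most $2k$.
\end{lem}

\noindent{\it Proof:}
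The statement on the weight is clear. Let $(x,v)=(\sigma^2,w^2)\in Q$. Each of $\sigma,w$ lies in $\R\cup\ii\R$, and at least one lies in $\ii\R$. So $(\bar\sigma,\bar w)=(\eps_1\sigma,\eps_2w)$ for some pair of signs $(\eps_1,\eps_2)\neq(1,1)$. The four factors of $F(x,v)$ therefore form two conjugate pairs, and $F(x,v)\geq0$.

If $F(x,v)=0$, we may choose the square roots so that $G(\sigma,w)=0$. Conjugating, we see that $(\sigma,w)$ is also a zero of a sign change of $G$. There are only finitely many such points.
\hfill$\Box$\\

From now on we write $k=4n+r$ with $n\geq1$ and $0\le r\le3$, and we set
$$d_0=r,\qquad d_1=r+4,\qquad d_2=\dots=d_n=8 .$$
Let $0<t<1$, and let $a=(a_{jl})$, where $0\le j\le n$ and $1\le l\le d_j$, be a family of positive numbers. We denote by $\one$ the family all of whose entries are $1$. Put
$$m_j(\sigma)=\prod_{l=1}^{d_j}\bigl(a_{jl}+(-1)^j\sigma\bigr).$$

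\begin{dfn}
The {\em chain} with parameters $(t,a)$ is the sequence of polynomials $K_n=1$, $K_{n-1}=w$ and
\begin{equation}\label{recurrence}
K_{j-2}=wK_{j-1}+t^{2j-3}m_j(\sigma)K_j,\qquad j=n,n-1,\dots,2.
\end{equation}
We associate to it the polynomial $G_{t,a}=m_0K_0+m_1K_1$, whose norm we denote by $F_{t,a}$.
\end{dfn}

By descending induction,
$$K_h=\sum_J w^{\,n-h-2|J|}\prod_{j\in J}t^{2j-3}m_j ,$$
where $J$ runs over the subsets of $\{h+2,\dots,n\}$ containing no two consecutive integers. In particular, $K_h$ is monic of degree $n-h$ in $w$, and it is even or odd in $w$.

It follows that the coefficient of $w^{n-j}$ in $G_{t,a}$ has degree at most $r+4j$ in $\sigma$, so that $G_{t,a}$ has weight at most $k$. The lowest power of $t$ in this coefficient comes from $J=\{2,4,\dots,j\}$ if $j$ is even, and from $J=\{3,5,\dots,j\}$ if $j$ is odd. Since $2j-3=\binom j2-\binom{j-2}2$, we obtain
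\begin{equation}\label{expansion}
G_{t,a}=\sum_{j=0}^n t^{\binom j2}\bigl(c_j(\sigma)+t\,e_j\bigr)w^{n-j},\qquad c_j=m_jm_{j-2}m_{j-4}\cdots,
\end{equation}
where the $e_j$ are polynomials in $t$, $a$ and $\sigma$, and the product ends with $m_0$ or $m_1$. For $a=\one$ we have $c_j=(1+(-1)^j\sigma)^{r+4j}$.

We first count the zeros with $x<0$.

\begin{lem}\label{left}
There are $t\in(0,1)$ and $s_0,C>0$ such that, for all $a$ close enough to $\one$, the polynomial $F_{t,a}$ is admissible and has at least $4n^2+(2r-1)n$ zeros with $x\le-s_0^2$ and $|v|\le C$.
\end{lem}

\noindent{\it Proof:}
For $1\le j\le n$ put $N_j=2r+8j-4$. Let $\theta_0=\pi/(4N_n)$, and let $I=[s_0,s_1]$ be the image of $[\theta_0,\frac\pi2-\theta_0]$ under $\theta\mapsto s=\tan\theta$.

Fix $j$ and substitute $w=t^{j-1}u$ in \eqref{expansion}. The term with index $h$ acquires the exponent $\binom h2+(j-1)(n-h)$ of $t$, which is smallest exactly for $h=j-1$ and $h=j$. After division by this smallest power we get a polynomial whose value at $t=0$ is
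$$u^{n-j}\bigl(c_{j-1}(\sigma)u+c_j(\sigma)\bigr).$$
For $\sigma=\ii s$ and $a=\one$ it has the simple nonzero root $u_j(s)=-c_j(\ii s)/c_{j-1}(\ii s)$, and
$$\arg u_j(s)=\pi+(-1)^jN_j\theta .$$
By the implicit function theorem, for $(t,a)$ near $(0,\one)$ with $t>0$ the polynomial $G_{t,a}(\ii s,\cdot)$ has a root $w_j(s)$, continuous in $s\in I$, such that $t^{1-j}w_j\to u_j$ uniformly as $(t,a)\to(0,\one)$.

Along $I$ the number $N_j\theta$ increases from $N_j\theta_0$ to $N_j\frac\pi2-N_j\theta_0$, and $0<N_j\theta_0\le\frac\pi4$. So we can fix a small $t>0$ and a neighborhood of $\one$ on which the following hold.
\begin{itemize}
\item[(1)] $|w_1(s)|>\dots>|w_n(s)|>0$ on $I$, and $|w_1(s)|^2$ is bounded by a constant $C$.
\item[(2)] No $w_j(s_0)$ lies in $\R\cup\ii\R$.
\item[(3)] A continuous argument of $w_j$ takes at least $N_j-1$ different values in $\frac\pi2\Z$ along $I$.
\end{itemize}
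Each value in (3) gives a real zero $(-s^2,w_j(s)^2)$ of $F_{t,a}$. These zeros are distinct by (1), and their number is $\sum_{j=1}^n(N_j-1)=4n^2+(2r-1)n$.

It remains to check the hypothesis of Lemma~\ref{norm}. Suppose that $G_{t,a}$ and one of its sign changes have a nonconstant common factor. This factor involves $w$, since the coefficients $m_0$ and $m_1$ of $w^n$ and $w^{n-1}$ are coprime. Its leading coefficient in $w$ divides $m_0$, so it does not vanish at $\ii s_0$. Hence the two polynomials have a common root for $\sigma=\ii s_0$. There the roots of $G_{t,a}$ are the numbers $w_j=w_j(s_0)$, and those of the three sign changes are the numbers $\bar w_j$, $-w_j$ and $-\bar w_j$, respectively. By (1), a common root would give $w_j\in\{\bar w_j,-w_j,-\bar w_j\}$ for some $j$. This contradicts (2).
\hfill$\Box$\\

The zeros with $x>0$ appear where the chain breaks, that is, where some $m_j$ vanishes. Their abscissas are therefore known exactly.

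\begin{lem}\label{right}
For every $t\in(0,1)$ there is $c>0$ with the following property. If $a$ is close enough to $\one$ and its entries are pairwise distinct, then $F_{t,a}$ has at least $(n-1)(2n+r)$ real zeros with $v\le-c$ on the lines $x=a_{jl}^2$.
\end{lem}

\noindent{\it Proof:}
Consider the root $\sigma_{jl}=-(-1)^ja_{jl}$ of $m_j$, and put $h=|j-1|$. We claim that $K_h(\sigma_{jl},\cdot)$ divides $G_{t,a}(\sigma_{jl},\cdot)$. For $j=0$ and $j=1$ this is clear from the definition of $G_{t,a}$. For $j\geq2$, the relation \eqref{recurrence} becomes $K_{j-2}=wK_{j-1}$ at $\sigma_{jl}$. Then $K_{j-1}$ divides all of $K_{j-1},K_{j-2},\dots,K_0$, and the claim follows.

Let us compute $K_h(\sigma_{jl},\cdot)$ for $a=\one$. In this case, for $p\geq2$, we have $m_p(\sigma_{jl})=2^8$ if $p\equiv h \pmod 2$, and $m_p(\sigma_{jl})=0$ otherwise. So for $2\le p\le n$ with $p\equiv h \pmod 2$ we get $K_{p-1}=wK_p$, and hence $K_{p-2}=(w^2+2^8t^{2p-3})K_p$. Therefore
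$$K_h(\sigma_{jl},w)=w^{\epsilon}\prod_{\substack{h+2\le p\le n\\ p\equiv h\ (2)}}\bigl(w^2+2^8t^{2p-3}\bigr),$$
where $\epsilon\in\{0,1\}$ is the parity of $n-h$.

For every $a$, the expression $w^{-\epsilon}K_h(\sigma_{jl},w)$ is a real monic polynomial in $v=w^2$ of degree $\lfloor(n-h)/2\rfloor$. We have just seen that its roots are simple and negative for $a=\one$. For $a$ near $\one$ they remain real, simple and less than $-c$, where $c=t^{2n}$. Each root $v$ gives a zero $(a_{jl}^2,v)$ of $F_{t,a}$.

If the $a_{jl}$ are distinct, so are all these zeros. Their number is
$$r\Bigl\lfloor\frac{n-1}2\Bigr\rfloor+(r+4)\Bigl\lfloor\frac n2\Bigr\rfloor+8\sum_{p=1}^{n-1}\Bigl\lfloor\frac p2\Bigr\rfloor
=r(n-1)+4\sum_{p=1}^n(p-1)=(n-1)(2n+r),$$
where we used $\lfloor\frac p2\rfloor+\lfloor\frac{p-1}2\rfloor=p-1$.
\hfill$\Box$\\

\section{Finite forms in the plane}\label{plane}

We can now combine the two preceding sections. The order in which the parameters are chosen matters: first $t$, then $A$, then $a$, and finally $B$.

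\begin{thm}\label{main}
Let $k\geq4$, and let $r\in\{0,1,2,3\}$ be the residue of $k$ modulo $4$. Then
$$\tfrac32k(k-2)-\tfrac12r(3r+2)\ \le\ \delta(k)\ \le\ \tfrac32k(k-1)+1 .$$
In particular, $\lim_{k\to\infty}\delta(k)/k^2=\frac32$.
\end{thm}

\noindent{\it Proof:}
The upper bound is Proposition~\ref{upper}. For the lower bound, take $t$, $s_0$ and $C$ from Lemma~\ref{left}, and then $c$ from Lemma~\ref{right}. Choose $A>C/s_0^2$. Since $\rho_A(1)=0$, we can choose $a$ with distinct entries, so close to $\one$ that both lemmas apply and $\rho_A(a_{jl}^2)>-c$ for all $j$ and $l$.

The polynomial $F_{t,a}$ is admissible and has weight at most $2k$. The zeros given by Lemma~\ref{left} satisfy $v\le C<As_0^2\le\rho_A(x)$. Those given by Lemma~\ref{right} satisfy $v\le-c<\rho_A(x)$. The two sets are disjoint, since $x$ has opposite signs on them. By Proposition~\ref{fold},
$$\delta(k)\ \geq\ 4\bigl(4n^2+(2r-1)n+(n-1)(2n+r)\bigr)=24n^2+12rn-12n-4r .$$
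Substituting $4n=k-r$ gives the stated bound.
\hfill$\Box$\\

A {\em cubature formula} of degree $d$ for a positive measure $\mu$ on $\R^2$ is a finitely supported positive measure with the same moments as $\mu$ up to degree $d$. The points of its support are called {\em nodes}. Let $\gamma(d)$ be the least integer such that every measure with finite moments of all orders has a cubature formula of degree $d$ with at most $\gamma(d)$ nodes. Riener and Schweighofer \cite{RS} proved that $\gamma(2k-1)\le\frac32k(k-1)+1$ for all $k\geq1$. The passage from zeros to lower bounds for $\gamma$ is standard (cf. \cite{DS}).

\begin{cor}\label{cubature}
We have $\gamma(d)=\frac38d^2+O(d)$.
\end{cor}

\noindent{\it Proof:}
Take a finite form $f$ of degree $2k$ without multiple factors that has $\delta(k)$ real zeros, and choose an affine chart containing all of them. Let $\mu$ be the sum of the unit masses at these zeros. A cubature formula of degree $2k$ for $\mu$ gives $f$ the integral $0$, so its nodes are zeros of $f$. By Lemma~\ref{interpolation} it coincides with $\mu$. Thus
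$$\delta(k)\le\gamma(2k)\le\gamma(2k+1)\le\tfrac32k(k+1)+1,$$
and Theorem~\ref{main} applies.
\hfill$\Box$\\

\section{Finite sections on real surfaces}\label{surfaces}

To treat an arbitrary surface, we place many copies of one finite form near a real point, each at its own scale. This is a variant of Viro's patchworking, in the form for singular points developed by Shustin \cite{Sh}. The role of monomials is played by the leading terms of sections, as in the work of Okounkov \cite{O}. Nonnegativity allows a direct argument.

We use multi-index notation, and pairs are multiplied and divided componentwise. For $\eps\in\R^M$, we write $|\eps|=\max|\eps_j|$. The following lemma provides the piece to be glued.

\begin{lem}\label{piece}
Let $\kappa\geq1$ and $M=2\delta(\kappa)$. There are real polynomials $g_\eps(u_1,u_2)$ of degree at most $2\kappa$ in each variable, depending affinely on $\eps\in\R^M$, disjoint closed balls $D_1,\dots,D_M\subset(\C^*)^2$ with real centers, and a number $\eps_0>0$, such that the following hold for $|\eps|\le\eps_0$, with $U_j=D_j\cap\R^2$.
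\begin{itemize}
\item[(1)] $g_\eps\geq0$ on $\R^2\setminus\bigcup U_j$.
\item[(2)] $|\min_{U_j}g_\eps-\eps_j|\le\eps_0/2$ for all $j$.
\item[(3)] $g_\eps$ has no critical point on the spheres $\partial D_j$.
\end{itemize}
\end{lem}

\noindent{\it Proof:}
By Remark~\ref{reduced}, there is a finite form $f$ of degree $2\kappa$ without multiple factors that has $\delta(\kappa)$ real zeros. After a projective transformation, all the zeros have the form $(1:p:q)$ with $q<0$. Put $g=f(1,u_1+u_2,u_1u_2)$. This is a finite section of bidegree $(2\kappa,2\kappa)$ on $\PP^1\times\PP^1$, whose real zeros $p_1,\dots,p_M$ lie in $(\R^*)^2$. It has no multiple factors, because the branch conic has infinitely many real points and so is not a component of $\{f=0\}$. In particular, each $p_j$ is an isolated complex critical point of $g$.

By Lemma~\ref{interpolation} there are polynomials $l_1,\dots,l_M$ of the same bidegree with $l_j(p_j)=1$ and $l_h(p_j)=0$ for $h\neq j$. Put $g_\eps=g+\sum\eps_hl_h$. Choose $D_j$ centered at $p_j$ and so small that $p_j$ is the only critical point of $g$ in it and that $|\sum\eps_hl_h-\eps_j|\le|\eps|/2$ on it for all $\eps$. This gives (2), since $\min_{U_j}g=0$. Properties (1) and (3) hold for small $\eps_0$, by compactness of $\R P^1\times\R P^1$ and of the spheres.
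\hfill$\Box$\\

\begin{thm}\label{general}
Let $X$ be a real surface with $X_\R\neq\emptyset$, and let $L$ be an ample real line bundle on $X$. Then
$$\lim_{k\to\infty}\frac{\delta(X,kL)}{k^2}=\frac32\,L^2 .$$
\end{thm}

\noindent{\it Proof:}
By Proposition~\ref{upper}, only the lower bound is needed. We fix $\kappa$ and the data of Lemma~\ref{piece}.

We first carry $g_\eps$ over to $X$. Choose $o\in X_\R$, a very ample multiple $H=hL$, and sections $z_0,z_1,z_2$ of $H$ without common zeros such that $\xi=(z_1/z_0,z_2/z_0)$ is a coordinate system centered at $o$. We identify a neighborhood of $o$ with its image under $\xi$, and we trivialize $L$ there, over $\R$, so that $z_0(o)^2=1$. The map $\pi=(z_0:z_1:z_2)$ is finite. Let $e$ be a sum of squares of sections of $2\kappa H$ whose only real zero is $o$. We scale it so that $e/z_0^{4\kappa}>2\eps_0$ at the other real points of $\pi^{-1}(\pi(o))$. For a pair $\lambda$ of positive numbers and for $|\eps|\le\eps_0$, put
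$$\phi_{\lambda,\eps}=z_0^{4\kappa}g_\eps(\xi/\lambda)+e .$$
This is a section of $4\kappa H$. If $\lambda$ is small, it is nonnegative on $X_\R$ outside the discs $\lambda U_j$ of the chart at $o$. Indeed, by (1) the first summand can be negative only on the sets $\pi^{-1}(\lambda U_j)$, and by (2) it is at least $-\frac32\eps_0z_0^{4\kappa}$ there. The real points of these sets outside the chart are close to the other real points of $\pi^{-1}(\pi(o))$, where $e$ prevails.

Next we choose the scales. Order the monomials $\xi^\alpha$ by the value of $\alpha_1+\sqrt2\,\alpha_2$. The lowest terms of the Taylor series of the nonzero sections of $mL$ have exactly $h^0(mL)$ different exponents. So there is a set $\Gamma$ of at least $h^0(mL)/(\kappa+1)^2$ such exponents which are all congruent modulo $(\kappa+1)\Z^2$. For $\alpha\in\Gamma$, let $s_\alpha$ be a section of $mL$ with lowest term $\xi^\alpha$. Given $t,\eta>0$, put
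$$\lambda_\alpha=\bigl(\eta\,t^{-\alpha_1},\ \eta^{\sqrt2}\,t^{-\alpha_2}\bigr),\qquad b_\alpha=t^{-\langle\alpha,\alpha\rangle-\kappa(\alpha_1+\alpha_2)}.$$
For a family $\eps=(\eps_\alpha)_{\alpha\in\Gamma}$ in the cube $W=\{|\eps_\alpha|\le\eps_0\text{ for all }\alpha\}$, we define a section of $2kL$, where $k=m+2\kappa h$, by
$$S_\eps=\sum_{\beta\in\Gamma}b_\beta\,\lambda_\beta^{-2\beta}\,s_\beta^2\,\phi_{\lambda_\beta,\eps_\beta}.$$

Consider the rescaled functions $S_{\eps,\alpha}(u)=b_\alpha^{-1}u^{-2\alpha}S_\eps(\lambda_\alpha u)$ on a compact neighborhood of $\bigcup D_j$ in $(\C^*)^2$. As $\eta\to0$ with $t$ fixed, they converge uniformly in $(u,\eps)$ to
$$u^{-2\alpha}\sum_{\beta\in\Gamma}\frac{b_\beta}{b_\alpha}\,(t^{\beta-\alpha}u)^{2\beta}\,g_{\eps_\beta}(t^{\beta-\alpha}u),\qquad t^{\beta-\alpha}=(t^{\beta_1-\alpha_1},t^{\beta_2-\alpha_2}).$$
The term $\beta=\alpha$ is $g_{\eps_\alpha}(u)$. In any other term, a monomial of $g_{\eps_\beta}$ with exponent $(\kappa,\kappa)+\omega$, where $|\omega|\le\kappa$, comes with $t$ raised to the power
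$$\langle\beta-\alpha,\beta-\alpha\rangle+\langle\beta-\alpha,\omega\rangle .$$
This is positive, because the nonzero entries of $\beta-\alpha$ exceed $\kappa$ in absolute value. Hence, taking first $t$ and then $\eta$ small, we make each $S_{\eps,\alpha}$ as close to $g_{\eps_\alpha}$ as we wish, and the discs $\lambda_\alpha U_j$ pairwise disjoint. Outside these discs $S_\eps\geq0$ on $X_\R$.

For large $k$ there is a section of $2kL$ which is positive on $X_\R$. We add a very small multiple of it to $S_\eps$, keeping the notation. Then, for all $\eps\in W$, the section $S_\eps$ is positive outside the discs, the functions $S_{\eps,\alpha}$ have no critical points on the spheres $\partial D_j$, and the numbers $\mu_{\alpha,j}(\eps)=\min_{U_j}S_{\eps,\alpha}$ satisfy $|\mu_{\alpha,j}(\eps)-\eps_{\alpha,j}|\le\eps_0$.

The continuous map $\eps\mapsto\eps-\mu(\eps)$ thus sends $W$ to itself. By Brouwer's theorem there is $\eps\in W$ with $\mu(\eps)=0$. For this value, $S_\eps$ is nonnegative on $X_\R$ and vanishes somewhere in each of the $M|\Gamma|$ discs. Its real zeros are critical points of the functions $S_{\eps,\alpha}$. The critical set of such a function in $D_j$ is a compact analytic subset of the open ball, and so it is finite. Therefore $S_\eps$ is a finite section, and
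$$\delta(X,kL)\ \geq\ \frac{2\delta(\kappa)}{(\kappa+1)^2}\,h^0\bigl((k-2\kappa h)L\bigr).$$
By Riemann--Roch, $\liminf\delta(X,kL)/k^2\geq L^2\,\delta(\kappa)/(\kappa+1)^2$. We let $\kappa\to\infty$ and apply Theorem~\ref{main}.
\hfill$\Box$\\

\begin{thebibliography}{99}

\bibitem{BDIM} E. Brugall\'e, A. Degtyarev, I. Itenberg, F. Mangolte, {\em Real algebraic curves with large finite number of real points}, Eur. J. Math. 5 (2019), 686--711.

\bibitem{CLR} M.-D. Choi, T.-Y. Lam, B. Reznick, {\em Real zeros of positive semidefinite forms. I}, Math. Z. 171 (1980), 1--26.

\bibitem{DK} A. Degtyarev, V. Kharlamov, {\em Topological properties of real algebraic varieties: du c\^ot\'e de chez Rokhlin}, Russian Math. Surveys 55 (2000), 735--814.

\bibitem{DS} P. J. di Dio, K. Schm\"udgen, {\em The multidimensional truncated moment problem: Carath\'eodory numbers}, J. Math. Anal. Appl. 461 (2018), 1606--1638.

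\bibitem{KOS} R. Kenyon, A. Okounkov, S. Sheffield, {\em Dimers and amoebae}, Ann. of Math. 163 (2006), 1019--1056.

\bibitem{O} A. Okounkov, {\em Brunn--Minkowski inequality for multiplicities}, Invent. Math. 125 (1996), 405--411.

\bibitem{P} I. Petrowsky, {\em On the topology of real plane algebraic curves}, Ann. of Math. 39 (1938), 189--209.

\bibitem{RS} C. Riener, M. Schweighofer, {\em Optimization approaches to quadrature: new characterizations of Gaussian quadrature on the line and quadrature with few nodes on plane algebraic curves, on the plane and in higher dimensions}, J. Complexity 45 (2018), 22--54.

\bibitem{S} N. Salepci, {\em Invariants of real Lefschetz fibrations}, arXiv:1101.1380.

\bibitem{Sh} E. Shustin, {\em Gluing of singular and critical points}, Topology 37 (1998), 195--217.

\end{thebibliography}

\end{document}
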